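\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\def\bF{\mathbb F} \def\bQ{\mathbb Q} \def\bZ{\mathbb Z}
\def\cA{\mathcal A} \def\cB{\mathcal B} \def\cE{\mathcal E}
\def\cG{\mathcal G} \def\cO{\mathcal O}
\def\fp{\mathfrak p} \def\fq{\mathfrak q}
\def\bx{\mathbf x}

\begin{document}
\title{Values of forms with a large prime factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The numbers $3, 34, 65, 96, 245, 307, \dots$ are the values of $a^5+2b^5$ at positive integers. We prove that, for a positive proportion of the pairs $a,b \le N$, this value has a prime factor exceeding $N^{19/9}$. For any irreducible binary form of odd degree $d \ge 3$ we obtain the exponent $2+4/(9d-9)$, passing the exponent $2$ that comes from the level of distribution. There is a similar gain for every irreducible norm form whose degree is not a multiple of its number of variables. The argument also sharpens Jutila's bound for the greatest prime factor of a short block of consecutive integers, for most lengths of block. The main tools are lattice point counting and an upper bound sieve.
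\end{abstract}
\maketitle

\section{Introduction}

Let $P(n)$ be the greatest prime factor of a nonzero integer $n$, with $P(\pm1)=1$. Chebyshev's problem asks for values of a polynomial having a prime factor much larger than the number of values examined. For an irreducible nonlinear polynomial $f$ in one variable, Tenenbaum \cite{Ten} proved that $P(f(1)\cdots f(N))$ eventually exceeds $N \exp((\log N)^c)$, for any $c<2-\log 4$. A power of $N$ was gained by Hooley \cite{Hoo} for $n^2+1$, and by Heath-Brown \cite{HB} for $n^3+2$. For recent work on other polynomials, see \cite{DM}, \cite{Erm}, and \cite{Lee}.

Now let $F \in \bZ[a,b]$ be an irreducible binary form of degree $d \ge 3$, and consider its $N^2$ values with $1 \le a,b \le N$. Greaves \cite{Gre} showed that they have level of distribution $N^{2-\eps}$; see also Daniel \cite{Dan}. Chebyshev's method then supplies a prime factor exceeding $N^{2-\eps}$. Cubic forms represent primes, barring local obstructions, by work of Heath-Brown and Moroz \cite{HBM}. For general forms of any given degree $d \ge 5$, however, we know of no earlier exponent larger than $2$. We obtain one in every odd degree.

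\begin{thm} \label{Binary}
Let $F$ be an irreducible binary form of odd degree $d \ge 3$, with integer coefficients. If $N$ is large, then at least $N^2/200$ pairs of integers $1 \le a,b \le N$ satisfy
\[
P(F(a,b)) > N^{2+\frac{4}{9(d-1)}}.
\]
\end{thm}

The proof works in any number of variables. Let $K$ be a number field of degree $d$, and let $2 \le k<d$. Let $\omega_1, \dots, \omega_k$ be algebraic integers that generate $K$ and are linearly independent over $\bQ$, with $\omega_1$ a positive rational integer. Put
\begin{equation} \label{NormForm}
\xi(\bx) = x_1\omega_1 + \cdots + x_k\omega_k, \qquad F(\bx) = N_{K/\bQ}(\xi(\bx)).
\end{equation}

\begin{thm} \label{Norm}
Let $F$ be as in \eqref{NormForm}, and suppose that $d \equiv r \pmod k$ with $0<r<k$. If $N$ is large, then a proportion at least $r^2/(6k^2)$ of the points $\bx \in \{1,\dots,N\}^k$ satisfy
\[
P(F(\bx)) > N^{k+\frac{r(k-r)}{3(d-r)}}.
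\]
\end{thm}

The interest here is in the range $d>2k$. When $d<2k$ our argument reduces to the usual Chebyshev--Hooley method, and for $\omega_i=\omega^{i-1}$ and $k \ge 3d/4$ Maynard \cite{May} has obtained prime values. We do not treat the case $k \mid d$, which includes binary forms of even degree.

Our last result concerns the integers $u+1, \dots, u+h$, where $u=h^\lambda$. Using Vinogradov's exponential sum estimates, Jutila \cite{Jut} proved that
\[
P((u+1)\cdots(u+h)) \gg h^{1+c_1/\lambda^2} \qquad \Bigl( \frac32 \le \lambda \le \frac{c_2\sqrt{\log h}}{\log\log h} \Bigr),
\]
where $c_1$ and $c_2$ are positive constants. We replace $\lambda^2$ by $\lambda$, provided that the distance $\|\lambda\|$ from $\lambda$ to the nearest integer is not small.

\begin{thm} \label{Block}
Let $\eps>0$, and let $h$ be an integer that is large in terms of $\eps$. Let $u=h^\lambda$ be an integer, with $\lambda>1$ and $\|\lambda\| \ge \eps$. Then at least $\eps^2h/6$ integers $n \in (u,u+h]$ satisfy
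\[
P(n) > h^{1+\frac{\|\lambda\|}{6\lambda}}.
\]
\end{thm}

No upper bound on $\lambda$ is required. For $\lambda = o(\log h/\log\log h)$, the conclusion is also stronger than Shorey's general estimate \cite{Sho}, which has order $h \log h \log\log h/\log\log\log h$.

To see why the parity of the degree matters, take a quintic form, and imagine that no value has a prime factor much above $N^2$. A value has size about $N^5$, so it contains at most two primes of size about $N^2$. What is left after removing them has size about $N$, $N^3$, or $N^5$. The level of distribution shows that the geometric mean of this leftover part is about $N^2$, so the first possibility must occur at least half of the time. On the other hand, a divisor of size $N$ lies well within the level of distribution. We can therefore fix it and sieve its cofactor, and this shows that the leftover part seldom has size so close to $N$.

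The link between the number of large prime factors and the size of the smooth part goes back to Erd\H{o}s \cite{Erd52}, and is used in \cite{ES} and \cite[Lemma 2]{HB}. Those papers need a lower bound for the number of values whose smooth part is unusually large. Our observation is that an upper bound for the number of values whose smooth part is small will do instead, whenever the size of the values is not close to an integral power of the level. The idea of adding an upper bound sieve to Chebyshev's method is due to Hooley \cite{Hoo}, and our treatment of the level of distribution follows \cite{Dan} and \cite{May}.

Throughout, $p$ is a prime, $\tau$ is the divisor function, $\mu$ is the M\"obius function, and $\gamma$ is Euler's constant. The \emph{$X$-smooth part} of $n$ is its largest divisor having no prime factor above $X$. Implied constants may depend on the form, on $\eps$, and on other fixed parameters.

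\section{A counting inequality}

All three theorems will be deduced from one inequality. For $0<w<\theta<1$, put $\beta=\theta-w$ and
\[
\delta(\theta,w) = \frac1{1+\beta} \Bigl( \beta-2w-2\beta\log\Bigl(1+\frac{w}{1-\theta}\Bigr) \Bigr).
\]

\begin{lemma} \label{Key}
Fix $0<w<\theta<1$, and let $X$ tend to infinity along some sequence. For each $X$, let $m$ be a positive integer, and let $\cA$ be a list of $A$ positive integers, with repetitions allowed. Suppose that each term $n$ is assigned a number $\sigma(n) \ge 0$, in such a way that the following hold.
\begin{enumerate}[\upshape(i)]
\item Uniformly for all but $o(A)$ terms, we have $n=X^{m+\theta+o(1)}$, and the $X$-smooth part of $n$ is $X^{\sigma(n)+o(1)}$.
\item We have $\sum_{n \in \cA} \sigma(n) \le (1+o(1))A$.
\item For any fixed $0<\alpha<\alpha'<1$, we have
\[
\#\{n \in \cA: \alpha<\sigma(n) \le \alpha'\} \le \Bigl( \frac{2(\alpha'-\alpha)}{1-\alpha'}+o(1) \Bigr) A.
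\]
\end{enumerate}
Then at least $(\delta(\theta,w)-o(1))A$ terms satisfy $P(n)>X^{1+w/m}$.
\end{lemma}

\begin{proof}
Let $\cG$ consist of the terms with $P(n)>X^{1+w/m}$, and let $\cE$ consist of the exceptions to (i). By (ii),
\begin{equation} \label{Mean}
\sum_{n \in \cA} (1+\beta-\sigma(n)) \ge (\beta-o(1))A.
\end{equation}
The terms in $\cG \cup \cE$ contribute at most $(1+\beta)\#\cG+o(A)$ to this sum.

Take any other term $n$, and let $j$ be the number of its prime factors exceeding $X$, counted with multiplicity. Their product lies between $X^j$ and $X^{j+jw/m}$. For large $X$ we have $n<X^{m+1}$, so $j \le m$.

If $j \le m-1$, then the product is at most $X^{m-1+w}$, and (i) gives $\sigma(n) \ge 1+\beta-o(1)$. These terms contribute at most $o(A)$ to the sum in \eqref{Mean}.

If $j=m$, then (i) gives
\[
\beta-o(1) \le \sigma(n) \le \theta+o(1).
\]
Enlarge $[\beta,\theta]$ slightly within $(0,1)$, divide it into a fixed number of short intervals, and apply (iii) to each. Letting the enlargement and the mesh tend to zero, we find that these terms contribute at most $(I+o(1))A$, where
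\[
I = \int_\beta^\theta \frac{2(1+\beta-\sigma)}{1-\sigma}\,d\sigma = 2w+2\beta\log\Bigl(1+\frac{w}{1-\theta}\Bigr).
\]
Thus $(1+\beta)\#\cG \ge (\beta-I-o(1))A$, as claimed.
\end{proof}

The integer $m$ may vary with $X$, which will be needed for Theorem \ref{Block}. We record two choices of parameters. First,
\begin{equation} \label{Half}
\delta\Bigl(\frac12,\frac19\Bigr) = \frac{3-14\log(11/9)}{25} = 0.0076\ldots > \frac1{200}.
\end{equation}
Second, if $w=\theta(1-\theta)/3$, then the inequalities $\beta<\theta$ and $\log(1+\theta/3)<\theta/3$ give
\[
(1+\beta)\delta(\theta,w) > \theta-3w-\frac{2\theta^2}3 = \frac{\theta^2}3.
\]
Hence
\begin{equation} \label{General}
\delta\Bigl(\theta,\frac{\theta(1-\theta)}3\Bigr) > \frac{\theta^2}6 \qquad (0<\theta<1).
\end{equation}

\section{A bound for forms}

Here we prove Theorems \ref{Binary} and \ref{Norm}. Let $F$ be as in \eqref{NormForm}, and write $d=mk+r$ with $0<r<k$. Fix $\eta>0$, small enough that $r/k+\eta d/k<1$, and put
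\[
X=N^{k/(1+\eta)}, \qquad \theta = \frac rk+\frac{\eta d}k.
\]
Then $N^d=X^{m+\theta}$. We apply Lemma \ref{Key} to the list of the $A=N^k$ numbers $|F(\bx)|$ with $\bx \in \cB = \{1,\dots,N\}^k$. These are nonzero, since $\xi$ vanishes on $\bZ^k$ only at the origin.

We begin by counting lattice points. Let $\Lambda$ be a sublattice of $\bZ^k$ of finite index, whose nonzero vectors have length at least $\kappa$. Then
\begin{equation} \label{Lattice}
\#(\Lambda \cap \cB) = \frac{N^k}{[\bZ^k:\Lambda]} + O\bigl((N/\kappa)^{k-1}\bigr).
\end{equation}
Indeed, \cite[Lemma 2]{MaVa} gives this with the error $O((1+N/\kappa)^{k-1})$, which suffices when $\kappa \le kN$. If $\kappa>kN$, then the left side is zero, and the main term is $O((N/\kappa)^k)$ by Minkowski's theorem.

For $q \ge 1$, let $g(q)$ be the proportion of the classes $\bx$ modulo $q$ for which $q \mid F(\bx)$. This is a multiplicative function. Define $R_q$ by
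\[
\#\{\bx \in \cB: q \mid F(\bx)\} = g(q)N^k+R_q,
\]
and let $\kappa(q)$ be the least length of a nonzero $\bx \in \bZ^k$ with $q \mid F(\bx)$. For a nonzero ideal $\fq$ of $\cO_K$, write
\[
\Lambda(\fq) = \{\bx \in \bZ^k: \xi(\bx) \in \fq\}.
\]

\begin{lemma} \label{Level}
There is a constant $c=c(\eta)>0$ such that
\[
\sum_{q \le X} (N/\kappa(q))^{k-1} \ll N^{k-c}, \qquad \sum_{q \le X} \mu^2(q)\tau(q)|R_q| \ll N^{k-c}.
\]
\end{lemma}

\begin{proof}
Separate the moduli according to whether or not $\kappa(q) \le X^{1/k}$. The divisor bound gives
\[
\sum_{q \le X} \kappa(q)^{1-k} \le \sum_{0<|\bx| \le X^{1/k}} \frac{\tau(|F(\bx)|)}{|\bx|^{k-1}} + X \cdot X^{(1-k)/k} \ll X^{1/k+\eps}.
\]
As $X^{1/k}=N^{1/(1+\eta)}$, the first estimate follows on taking $\eps$ small.

A prime $p$ divides $F(\bx)$ precisely when $\xi(\bx)$ lies in one of the at most $d$ prime ideals above $p$. Let $q$ be squarefree. By inclusion--exclusion, the indicator function of the condition $q \mid F(\bx)$ is a signed sum of the indicator functions of at most $\tau(q)^d$ lattices $\Lambda(\fq)$. Every point of each of these lattices satisfies $q \mid F(\bx)$, so we may use \eqref{Lattice} with $\kappa=\kappa(q)$. The main terms add up to $g(q)N^k$, whence
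\[
R_q \ll \tau(q)^d (N/\kappa(q))^{k-1}.
\]
The second estimate now follows from the first, after decreasing $c$.
\end{proof}

Let $\nu(p)$ be the number of prime ideals of norm $p$.

\begin{lemma} \label{Local}
For all large $p$, we have $g(p)=\nu(p)/p+O(p^{-2})$ and
\[
\#\{\bx \in \cB: p^2 \mid F(\bx)\} \ll \frac{N^k}{p^2} + (N/\kappa(p))^{k-1}.
\]
\end{lemma}

\begin{proof}
We may suppose that $p$ is unramified, and that it divides neither $\omega_1$ nor the index of the order $\bZ[\omega_1,\dots,\omega_k]$. If $\fp$ has norm $p$, then $\cO_K/\fp^j \cong \bZ/p^j\bZ$, and $\omega_1$ is a unit in this ring. So $\Lambda(\fp^j)$ has index $p^j$.

Next let $\fq$ be either a prime of degree at least two above $p$, or a product of two distinct primes above $p$. Then $\cO_K/\fq$ is an $\bF_p$-algebra of dimension at least two, generated by the images of the $\omega_i$. The image of $\omega_1$ spans $\bF_p$, and some other image must lie outside $\bF_p$. So $\Lambda(\fq)$ has index at least $p^2$.

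The formula for $g(p)$ follows by inclusion--exclusion. If $p^2 \mid F(\bx)$, then $\bx$ lies in one of the $O(1)$ lattices $\Lambda(\fp^2)$ and $\Lambda(\fq)$ just described, and \eqref{Lattice} gives the remaining assertion.
\end{proof}

Fix $p_0$ so that Lemma \ref{Local} applies, and $g(p) \le 1/2$, whenever $p>p_0$. By the prime ideal theorem,
\begin{equation} \label{Mertens}
\sum_{p_0<p \le y} g(p)\log p = \log y+O(1) \qquad (y \ge 2).
\end{equation}
We can now specify the numbers $\sigma$ in Lemma \ref{Key}. Put
\[
s(\bx) = \prod_{\substack{p_0<p \le X \\ p \mid F(\bx)}} p, \qquad \sigma(\bx) = \frac{\log s(\bx)}{\log X}.
\]
Lemma \ref{Level} and \eqref{Mertens} give
\[
\sum_{\bx \in \cB} \log s(\bx) = \sum_{p_0<p \le X} (g(p)N^k+R_p)\log p = N^k(\log X+O(1)),
\]
which is condition (ii).

\begin{lemma}
Condition {\upshape(i)} holds.
\end{lemma}

\begin{proof}
We have $F(\bx)=N^dF(\bx/N)$, and the real zeros of $F$ form a closed set of measure zero. Hence
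\[
N^d/\log N \le |F(\bx)| \ll N^d
\]
for all but $o(N^k)$ points of $\cB$. For these points, $|F(\bx)|=X^{m+\theta+o(1)}$.

Write the $X$-smooth part of $|F(\bx)|$ as $s(\bx)t(\bx)$, and fix $y>p_0$. By Lemmas \ref{Level} and \ref{Local}, the proportion of $\bx \in \cB$ such that $p^2 \mid F(\bx)$ for some $p \in (y,X]$ is $O(1/y)+o(1)$. For each $p$, the zeros of $F$ in $\bZ_p^k$ have Haar measure zero, so $g(p^v) \to 0$ as $v \to \infty$. Fix $v$ with $\sum_{p \le y} g(p^v) \le 1/y$. Then the proportion of $\bx \in \cB$ such that $p^v \mid F(\bx)$ for some $p \le y$ is at most $1/y+o(1)$. All other points have
\[
t(\bx) \le \prod_{p \le y} p^v,
\]
a bound independent of $N$. Since $y$ is arbitrary, we have $t(\bx) \le \log N$ for all but $o(N^k)$ points.
\end{proof}

For the last condition we need the linear sieve, in the following special case of \cite[Theorem 1]{Iwa}.

\begin{thm}[Rosser--Iwaniec] \label{Sieve}
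Let $\Pi$ be a product of distinct primes less than $z$. Suppose that, for each $\ell \mid \Pi$, a finite list of integers contains $g(\ell)M+E_\ell$ multiples of $\ell$. Here $M \ge 0$, and $g$ is multiplicative, with $0 \le g(p)<1$ for $p \mid \Pi$ and
\[
\prod_{\substack{y \le p<y' \\ p \mid \Pi}} (1-g(p))^{-1} \le \frac{\log y'}{\log y}\Bigl(1+\frac{L}{\log y}\Bigr) \qquad (2 \le y<y').
\]
Then the number of terms coprime to $\Pi$ is at most
\[
\bigl(e^\gamma+O_L((\log z)^{-1/3})\bigr) M \prod_{p \mid \Pi} (1-g(p)) + \sum_{\ell \mid \Pi,\ \ell \le z^2} |E_\ell|.
\]
\end{thm}

\begin{lemma}
Condition {\upshape(iii)} holds.
\end{lemma}

\begin{proof}
In this proof $s$ runs over the squarefree numbers whose prime factors all exceed $p_0$. Put
\[
z=X^{(1-\alpha')/2}, \qquad V(z) = \prod_{p_0<p<z} (1-g(p)), \qquad f(s) = \prod_{p \mid s} \frac{g(p)}{1-g(p)}.
\]
Take $s \in (X^\alpha,X^{\alpha'}]$, and let $\Pi$ be the product of the primes in $(p_0,z)$ that do not divide $s$. If $s(\bx)=s$, then $F(\bx)$ is divisible by $s$ and coprime to $\Pi$. We apply Theorem \ref{Sieve} to the values divisible by $s$, with $M=g(s)N^k$ and $E_\ell=R_{s\ell}$. By \eqref{Mertens} and the bound $g(p) \ll 1/p$, we may take $L$ to depend only on $F$. Thus, uniformly in $s$,
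\[
\#\{\bx \in \cB: s(\bx)=s\} \le (e^\gamma+o(1))N^kV(z)f(s) + \sum_{\ell \mid \Pi,\ \ell \le z^2} |R_{s\ell}|.
\]
Each modulus $q=s\ell$ is squarefree and at most $X$, and it arises from at most $\tau(q)$ pairs $(s,\ell)$. Summing over $s$ and using Lemma \ref{Level}, we get
\begin{equation} \label{Summed}
\frac{\#\{\bx \in \cB: \alpha<\sigma(\bx) \le \alpha'\}}{N^k} \le (e^\gamma+o(1))V(z) \sum_{X^\alpha<s \le X^{\alpha'}} f(s) + o(1).
\end{equation}

By \eqref{Mertens} and partial summation, the series $\sum_p (g(p)-1/p)$ converges. The limit
\[
C = \lim_{y \to \infty} \prod_{p \le y} \Bigl(1-\frac1p\Bigr) \prod_{p_0<p \le y} (1-g(p))^{-1}
\]
therefore exists and is positive, and Mertens's theorem gives
\begin{equation} \label{V}
V(z) \sim \frac{e^{-\gamma}}{C\log z}.
\end{equation}
Moreover $1+f(p)=(1-g(p))^{-1}$. Applying Abel's theorem to the logarithm of the Euler product, we find that
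\[
\sum_s \frac{f(s)}{s^t} = \prod_{p>p_0} \Bigl(1+\frac{f(p)}{p^t}\Bigr) \sim C\zeta(1+t) \sim \frac Ct \qquad (t \to 0^+).
\]
As $f \ge 0$, the Hardy--Littlewood Tauberian theorem \cite[Theorem 5.11]{MV} turns this into
\begin{equation} \label{Tauber}
\sum_{s \le y} f(s) \sim C\log y \qquad (y \to \infty).
\end{equation}
By \eqref{V} and \eqref{Tauber}, the right side of \eqref{Summed} is
\[
\frac{(\alpha'-\alpha)\log X}{\log z}+o(1) = \frac{2(\alpha'-\alpha)}{1-\alpha'}+o(1). \qedhere
\]
\end{proof}

All three conditions are now in place. Let $0<w<r/k$, and put $w'=w+\eta(m+w)$. Then $w'<\theta$, since $m+w<d/k$, and
\[
X^{1+w'/m} = N^{k(1+w/m)}.
\]
We use Lemma \ref{Key} with $w'$ in place of $w$, and then let $\eta \to 0$. Since $\delta$ is continuous,
\begin{equation} \label{Final}
\liminf_{N \to \infty} \frac{\#\{\bx \in \cB: P(F(\bx))>N^{k+kw/m}\}}{N^k} \ge \delta(r/k,w).
\end{equation}

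For Theorem \ref{Norm}, take $w=r(k-r)/(3k^2)$. Then $kw/m=r(k-r)/(3(d-r))$, and the right side of \eqref{Final} exceeds $r^2/(6k^2)$ by \eqref{General}.

For Theorem \ref{Binary}, write the binary form as $c_0\prod_{i=1}^d (a-\rho_ib)$. Changing its sign if necessary, we may suppose that $c_0>0$. With $\omega_1=c_0$ and $\omega_2=-c_0\rho_1$, the norm form \eqref{NormForm} is $c_0^{d-1}$ times the given form, and this constant factor does not affect the large prime factors. We have $k=2$, $r=1$, and $m=(d-1)/2$. Taking $w=1/9$ in \eqref{Final}, and using \eqref{Half}, gives the theorem.

\section{A bound for consecutive integers}

It remains to prove Theorem \ref{Block}. If it were false, there would be a sequence of counterexamples $(u,h)$, with $\eps$ fixed and $h \to \infty$. After passing to a subsequence, we may suppose that the fractional part of $\lambda$ tends to a limit $\theta \in [\eps,1-\eps]$. In Lemma \ref{Key}, take
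\[
X=A=h, \qquad m=\lfloor \lambda \rfloor, \qquad \cA=\{u+1,\dots,u+h\}.
\]
Every term lies in $(u,2u]$, and so equals $h^{m+\theta+o(1)}$.

To control high powers of primes, we use a device of Erd\H{o}s \cite{Erd55}. For each $p \le h$, mark one term $n_p$ whose $p$-adic valuation $v_p(n_p)$ is maximal. Set $\sigma(n)=0$ for the marked terms. For the others, let $h^{\sigma(n)}$ be the $h$-smooth part of $n$. Only $o(h)$ terms are marked, so (i) holds.

If $n \ne n_p$, then $v_p(n) \le v_p(n-n_p)$. Writing $n_p=u+i$, we deduce that
\[
\sum_{n \ne n_p} v_p(n) \le v_p\bigl((i-1)!\,(h-i)!\bigr) \le v_p(h!).
\]
The product of the $h$-smooth parts of the unmarked terms is therefore at most $h! \le h^h$, and (ii) holds.

For (iii) we use Selberg's sieve \cite[Theorem 3.2]{MV}. For $z \ge 2$, it shows that any interval of length $y$ contains at most $y/\log z+O(z^2)$ integers having no prime factor up to $z$. Suppose that $n \in \cA$ has $h$-smooth part $s \le h^{\alpha'}$. Then $n/s$ lies in an interval of length $y=h/s$, and has no prime factor up to $h$. Choosing $z=\sqrt y/\log y$, we see that the number of such $n$ is at most
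\[
(2+o(1))\frac{y}{\log y} \le (2+o(1))\frac{h}{s(1-\alpha')\log h},
\]
uniformly in $s$ and $u$. Summing over $h^\alpha<s \le h^{\alpha'}$ gives (iii).

By \eqref{General} and continuity, there is a $w$ with $\theta(1-\theta)/3<w<\theta$ and $\delta(\theta,w)>\eps^2/6$. We have $w>\|\theta\|/6$ and $\|\lambda\| \to \|\theta\|$, so $w/m>\|\lambda\|/(6\lambda)$ for large $h$. Lemma \ref{Key} now provides at least $\eps^2h/6$ terms with
\[
P(n)>h^{1+\|\lambda\|/(6\lambda)}.
\]
This contradicts the choice of the pairs $(u,h)$, and Theorem \ref{Block} follows.

\section{A final comment}

One expects that any exponent below $d$ is admissible in Theorem \ref{Binary}, with a proportion depending on the exponent. There is, however, a limit to what can be proved for every sequence of a given size and level. Let $0 \le \theta<1$ and $T=X^{1+\theta/m}$, choose a prime $p \in (T,2T]$, and consider the numbers $np^{m-1}$ with $n \le T$. Almost all of them have size $X^{m+\theta+o(1)}$, and each $q \le X$ divides $T/q+O(1)$ of them. Yet none has a prime factor above $2T$.

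For binary forms of odd degree, this limit corresponds to the exponent $2+2/(d-1)$, so our gain is within a factor $9/2$ of the best that such an argument could give. For even degree we have $\theta=0$, and the example leaves no room for a power gain. That case remains open, and appears to require information about divisors of $F(a,b)$ larger than $N^2$.

\end{document}
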